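\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\h}{\mathfrak H}
\newcommand{\ord}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\hgt}{{\rm ht}}
\newcommand{\e}{{\rm e}}
\newcommand{\lmod}{\backslash}
\newcommand{\eps}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ov}[1]{\overline{#1}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\begin{document}

\begin{center}
{\LARGE\sc Shimizu's Lift and\\ Random Waves at a Point}\\[12pt]
Claude. Autonomous unpublished manuscript\\[24pt]
{\Large\bf Abstract}
\end{center}

The Random Wave conjecture can be tested in two ways. One may fix an
eigenstate and sample it over the surface, or fix a point and sample over the
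spectrum. Watson's triple product identity \cite{wat} converts low moments of
the first kind into $L$-values. We treat the second kind, for which a general
point offers no such conversion.

Let $S$ be the hyperbolic surface attached to a maximal order in an indefinite
quaternion algebra over $\Q$, the modular surface included. Let $\psi_j$ be
its real Hecke--Maass cusp forms of mean square one, with spectral parameters
$t_j$. We prove unconditionally that at every Diophantine point $z$,
\[
\frac{\sum_{|t_j|\le T}L(1,\Ad\,\psi_j)\,\psi_j(z)^4}
{\sum_{|t_j|\le T}L(1,\Ad\,\psi_j)}\longrightarrow3,
\]
the Gaussian value. Almost every point is Diophantine; on the modular surface
$\sqrt2+i\sqrt[4]3$ is an example. More generally, all four-point correlations
within boundedly many wavelengths of $z$ are those of Berry's Gaussian field,
and the intensities at two arithmetically unrelated Diophantine points are
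uncorrelated. It follows that almost all eigenstates equidistribute on
suitable Cantor sets of arbitrarily small dimension. A Diophantine hypothesis
is needed: the fourth moment is unbounded at a residual set of points. The
closest earlier result at a fixed point is the upper bound of
Assing--Humphries \cite{ah} at Heegner points, which rests on Waldspurger's
formula.

By Watson's calculation of the adjoint of Shimizu's lift, the fourth moment is
the squared norm of a theta function. Steiner and Khayutin--Nelson--Steiner
\cite{st,kns} have used this to obtain upper bounds. An asymptotic formula
raises two problems. The first is to find the limiting distribution of the
theta function. We split off a unary factor, as Nelson does in \cite{nel}, and
apply Ratner's theorem to the ternary factor on ${\rm Sp}_6$. This accounts
for two of the three Gaussian pairings. The second problem is escape of mass.
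We show that the mass lost in the cusp is exactly the third pairing, and that
no other mass is lost. This general plan follows the work of Marklof
\cite{mar} and Eskin--Margulis--Mozes \cite{emm} on values of quadratic forms.

Our results fall short of the full conjecture. They are averages over the
spectrum and stop at order four. They have no rate of convergence, and we have
not removed the weight $L(1,\Ad\,\psi_j)$ from the moments.

\chapter{Automorphic Forms}

\section{Quaternion Orders and Diophantine Points}

Let $B$ be an indefinite quaternion algebra over $\Q$, with reduced
discriminant $d\ge1$, main involution $\iota$, norm $\nu$ and bilinear form
$\langle\alpha,\beta\rangle=\alpha\beta^\iota+\beta\alpha^\iota$. Real
quadratic spaces carry their self-dual measures. Fix a maximal order $\ord$,
write $\ord^{(n)}$ for its elements of norm $n$, and put
\[
S=\ord^{(1)}\lmod\h,\qquad \vol(S)=\tfrac\pi3\textstyle\prod_{p\mid d}(p-1).
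\]
The lattice $\ord$ has covolume $d$. Its dual satisfies
$\ord^*\subset d^{-1}\ord$ and $\ord^*\cap\Q=\Z$. Let $V\subset B$ be the
space of trace zero and $\Lambda=\ord\cap V$. Then $\ord$ is the union of two
cosets $(\Z+a)\oplus(\Lambda+\alpha)$, with $a\in\{0,\frac12\}$ and
$2\alpha\in\Lambda$.

Given $z\in\h$, identify $\h$ with the unit disc so that $z=0$. Then
$B_\infty$ consists of the matrices
\[
\beta=\begin{bmatrix}X&Y\\ \ov Y&\ov X\end{bmatrix},\qquad
\nu=|X|^2-|Y|^2,\quad d\beta=4\,dX\,dY,\quad \iota(X,Y)=(\ov X,-Y).
\]
For $v\in V_\infty$ put $\ell(v)={\rm Im}\,X(v)$ and
$\|v\|^2=\ell(v)^2+|Y(v)|^2$. An element $v\in\Lambda$ of negative norm acts
as the reflection in a geodesic $C_v$, which we call rational, and
\begin{equation}\label{geo}
|\ell(v)|=|\nu(v)|^{\frac12}\sinh\dist(z,C_v).
\end{equation}
We call $z$ \emph{Diophantine} if for some $0<\delta<1$,
\[
|\ell(v)|\gg\|v\|^{-1/\delta}\qquad\text{for all }0\ne v\in\Lambda.
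\]
For $d=1$ this says that $(1,{\rm Re}\,z,|z|^2)$ is a Diophantine vector. By
Liouville's inequality it then holds for every algebraic $z$ lying on no
rational geodesic. A CM point, i.e.\ one with $Y(v)=0$ for some
$0\neq v\in\Lambda$, is never Diophantine.

In the next two lemmas $z$ is Diophantine and $\eta,U>0$. By the \emph{slab}
we mean the set $\{|\ell(v)|\le\eta,\ \|v\|\le U\}$, and by the \emph{tube}
the set $\{|Y(v)|\le\eta,\ \|v\|\le U\}$. Both lemmas hold equally for a fixed
rational multiple of $\Lambda$.

\begin{lem}\label{points}
The number of non-zero points of $\Lambda$ is $\ll U^2(\eta^\delta+\eta)$ in
the slab, and $\ll U(\eta^\delta+\eta^2)$ in the tube.
\end{lem}
\begin{proof}
For $\eta\gg1$ these are volume bounds, so let $\eta$ be small. By hypothesis,
the lattice points in the slab, including $0$, are $\gg\eta^{-\delta}$ apart.
This gives the first bound.

Next suppose $0\ne v\in\Lambda$ and $|Y(v)|\le2\eta$. Choose
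$0\ne w\in\Lambda$ orthogonal to $v$ with $\|w\|\ll\|v\|$. From
$|\ell(v)\ell(w)|\le|Y(v)Y(w)|$ and $|\ell(v)|\asymp\|v\|$ we get
$\ell(w)\ll\eta$. Hence $\|v\|\gg\|w\|\gg\eta^{-\delta}$. So the lattice
points in the tube are also $\gg\eta^{-\delta}$ apart.
\end{proof}

\begin{lem}\label{pairs}
The number of pairs $(v,v')\ne(0,0)$ in $\Lambda^2$ with $\nu(v)=\nu(v')$ is
$\ll U^2(\eta^\delta+\eta^4)$ in the slab, and $\ll U(\eta^\delta+\eta^5)$ in
the tube.
\end{lem}
\begin{proof}
In the tube $|\ell(v)^2-\ell(v')^2|\le\eta^2$, so $v'$ lies within $O(\eta)$
of $\pm v$. Now use Lemma \ref{points}.

In the slab put $u=v-v'$ and $w=v+v'$, so that $\langle u,w\rangle=0$, and
double $\eta$ and $U$. Lemma \ref{points} disposes of the pairs with
$\|u\|\le2\eta$ or $\|w\|\le2\eta$. For the others write $u=lu_0$, $w=mw_0$
with $u_0,w_0$ primitive; by symmetry assume $1\le m\le l$.

Fix $l,m,u_0$. The plane lattice $u_0^\perp\cap\Lambda$ has covolume
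$\asymp\|u_0\|$. Since $|Y(u)|\gg\|u\|$, the plane $u_0^\perp$ is transverse
to the slab, and $w_0$ lies in a symmetric convex subset of it of area
$\ll\eta U/m^2$. Such a set contains $\ll1+\text{area}/\text{covolume}$
primitive vectors. Lemma \ref{points}, applied dyadically in $\|u_0\|$, bounds
the total by
\[
\sum_{l}\sum_{u_0}\Big(l+\frac{\eta U}{\|u_0\|}\Big)
\ll U^2(1+\eta)\sum_l\frac1l\Big(\big(\tfrac\eta l\big)^\delta+\tfrac\eta l\Big)
\ll U^2(\eta^\delta+\eta^2).\qedhere
\]
\end{proof}

\section{Hecke Operators}

Let $\psi_j$ $(j\ge1)$ be a basis of real cuspidal (for $d>1$, non-constant)
Hecke--Maass forms, orthonormal for the \emph{probability} measure on $S$.
Their Laplace eigenvalues are $\frac14+t_j^2$, and their unitarily normalized
Hecke eigenvalues are $\lambda_j(n)$. By Jacquet--Langlands they correspond to
distinct newforms of level $d$. Rankin--Selberg theory gives
\begin{equation}\label{rs}
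\frac1N\sum_{n\le N}\lambda_j(n)\lambda_{j'}(n)\longrightarrow\delta_{jj'}\,r_j,
\qquad r_j=\frac{L(1,\Ad\,\psi_j)}{\zeta(2)}\prod_{p\mid d}\frac p{p+1},
\end{equation}
and bounds the left side polynomially in $t_j,t_{j'}$, uniformly in $N$. The
spectral large sieve \cite{di} reads
\begin{equation}\label{ls}
\sum_{|t_j|\le T}\frac1{r_j}\Big|\sum_{n\le N}c_n\lambda_j(n)\Big|^2
\ll(T^2+N^{1+\eps})\sum|c_n|^2.
\end{equation}
Our averages are
\[
\E_T(c_j)=\sum_{|t_j|\le T}r_jc_j\Big/\sum_{|t_j|\le T}r_j.
\]

By \emph{test data} we mean a real radial $q\in C_c^\infty(\C)$ and an integer
$m\ge1$. Using the hyperbolic and Euclidean Laplacians respectively, define
\[
k_T(z_1,z_2)=(-T^{-2}\Delta)^m\,q\big(T\dist(z_1,z_2)\big),\qquad
k=(-\Delta)^mq.
\]
Write the Selberg transform of $k_T$ as $T^{-2}h_T(t)$. Then $h_T(\frac i2)=0$
and $h_T(t)\ll_A(1+|t|/T)^{-A}$. Locally uniformly in $s$,
\[
h_T(sT)\longrightarrow h(s)=\int_\C k(\xi)J_0(s|\xi|)\,d\xi.
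\]
The pre-trace formula \cite{is} is
\begin{gather}
\sum_{\gamma\in\ord^{(n)}}k_T(z_1,\gamma z_2)
=\frac{2\sqrt n}{\vol(S)\,T^2}\,(K_n+K_n^E),\label{pre}\\
K_n=\sum_{j\ge1}h_T(t_j)\lambda_j(n)\psi_j(z_1)\psi_j(z_2).\notag
\end{gather}
Here $K_n^E=0$ if $d>1$. If $d=1$, then with
$\lambda_t(n)=\sum_{ab=n}(a/b)^{it}$,
\[
K_n^E=\frac1{12}\int_\R h_T(t)\lambda_t(n)
E(z_1,\tfrac12+it)E(z_2,\tfrac12-it)\,dt.
\]

\section{Eisenstein Series}

Fix once and for all a real $\rho\in C_c^\infty(\R^+)$ with
$\int\rho(u)^2\,du/u=1$.

\begin{lem}\label{eis}
Let $d=1$. Uniformly for points in a compact set,
\[
\int_{-T}^T|E(z,\tfrac12+it)|^2\,dt\ll T^{1+\eps},\qquad
\lim_{N\to\infty}\sum_n\frac{\rho(n/N)^2}n|K_n^E|^2\ll T^{\frac74+\eps}.
\]
\end{lem}
\begin{proof}
The function $2\zeta(2s)E(z,s)$ is the Epstein zeta function of a binary form
$Q$. By its approximate functional equation and the mean value theorem for
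Dirichlet polynomials, the first bound reduces to the following: for
$N\le T^{1+\eps}$ there are $\ll NT^{2\eps}$ pairs $v,v'\in\Z^2$ with
$Q(v),Q(v')\le N$ and $|Q(v)-Q(v')|\le T^\eps$. Now $Q(v)-Q(v')$ is a
non-degenerate bilinear form in $v-v'$ and $v+v'$. When neither vanishes,
write them as $lu_0$ and $mw_0$ as in Lemma \ref{pairs}. The count is then
\[
\ll N+\sum_l\sum_{|u_0|\ll\sqrt N/l}
\Big(l+\frac{\sqrt N\,T^\eps}{l|u_0|}\Big)\ll NT^{2\eps}.
\]

For the second bound use Ramanujan's identity
\[
\sum_n\lambda_t(n)\lambda_{t'}(n)n^{-s}
=\zeta(2s)^{-1}\prod_{\pm,\pm}\zeta(s\pm it\pm it').
\]
Mellin inversion produces four residues, permuted by the sign changes of
$t,t'$. With $u=t-t'$, one of them is a smooth function of $u$ times
$N^{iu}\zeta(1+2iu)\zeta(1+2it)\zeta(1-2it')$. The function
\[
b(t)=h_T(t)E(z_1,\tfrac12+it)E(z_2,\tfrac12-it)
\]
is even and vanishes at $0$. So the residues combine into Dirichlet kernels,
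and the limit is a constant times $\int|b(t)\zeta(1+2it)|^2dt$. Finally apply
the first bound together with Young's estimate
$E(z,\frac12+it)\ll(1+|t|)^{3/8+\eps}$ \cite{you}.
\end{proof}

\section{Second Moments}

\begin{lem}\label{sharp}
Let $c_j=c_j(T)\ge0$, and let $W$ be a bounded function. Suppose that for all
test data,
\[
T^{-2}\sum_jh_T(t_j)^2c_j\longrightarrow\int_0^\infty h(s)^2W(s)\,s\,ds,
\]
and that $\limsup_TT^{-2}\sum_{|t_j|\le sT}c_j\to0$ as $s\to0$. Then
\[
T^{-2}\sum_{|t_j|\le T}c_j\longrightarrow\int_0^1W(s)\,s\,ds.
\]
If the $c_j$ do not depend on $T$, the second hypothesis is automatic.
\end{lem}
\begin{proof}
Each $s>0$ has $h(s)\ne0$ for some test data. Hence the measures
$T^{-2}\sum c_j\delta_{|t_j|/T}$ are locally bounded on $\R^+$, and dyadic
summation proves the last assertion. Let $\sigma$ be a vague limit of these
measures. Raising $m$ by one multiplies $h_T(t)$ by $(\frac14+t^2)/T^2$. So
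large $|t_j|/T$ contribute negligibly, and $\int h^2d\sigma=\int h^2Ws\,ds$.

Apply this with $q$, $q*q'$ and $q+q*q'$. We find that the finite measure
$h^2(d\sigma-Ws\,ds)$ annihilates the Fourier transform of every $q'$. These
are dense in $C_0[0,\infty)$, so $d\sigma=Ws\,ds$.
\end{proof}

\begin{lem}\label{second}
If $z$ is not a CM point, then
\[
\sum_{|t_j|\le T}r_j\psi_j(z)^2\sim\sum_{|t_j|\le T}r_j
\sim\frac{\vol(S)^2}{8d}\,T^2.
\]
\end{lem}
\begin{proof}
Put $M=T^{1.1}$, and let $\chi$ be smooth, compactly supported and equal to
$1$ near $0$. A shift of contour and the convexity bound \cite{mol} give
\[
\frac{L(1,\Ad\,\psi_j)}{\zeta(2)}
=\sum_{(n,d)=1}\frac{\lambda_j(n^2)}n\,\chi\Big(\frac nM\Big)
+O\big(M^{-\frac12+\eps}(1+|t_j|)^{\frac12+\eps}\big).
\]
Multiply by $T^{-2}h_T(t_j)^2\psi_j(z)^2$ and sum over $j$. The error
contributes $o(1)$ by the local Weyl law. To the main term apply (\ref{pre})
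with the kernel $k_T^\sharp=T^2\,k_T*k_T$. This kernel is bounded, is
supported at distance $O(1/T)$, and satisfies
$k_T^\sharp(z,z)\to\frac1{2\pi}\int h^2s\,ds$. The continuous spectrum
contributes $o(1)$ by Lemma \ref{eis}, so we obtain
\[
\frac{\vol(S)}2\sum_{(n,d)=1}\frac{\chi(n/M)}{n^2}
\sum_{\gamma\in\ord^{(n^2)}}k_T^\sharp(z,\gamma z)+o(1).
\]

Consider the terms $\gamma=a+v$ with $0\ne v\in V$ and $n\asymp N\ll M$. They
have $\|v\|\ll N$ and $Y(v)\ll N/T$. If $\nu(v)\ne0$, the equation
$n^2-a^2=\nu(v)$ has $O(N^\eps)$ solutions. If $\nu(v)=0$, then
$\|v\|\ll N/T$. So there are $O(N^{3/2})$ such terms, and they contribute
$O(N^{-1/2})$, locally uniformly in $z$. For fixed $N$ they are absent once
$T$ is large, because $z$ is not a CM point.

Thus only $\gamma=\pm n$ survive in the limit. Since
\[
\frac{\vol(S)}{2\pi}\prod_{p\mid d}\frac p{p+1}\sum_{(n,d)=1}\frac1{n^2}
=\frac{\vol(S)^2}{4d},
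\]
Lemma \ref{sharp} evaluates the first sum. For $d>1$, dominated convergence
allows us to integrate over $z\in S$, which evaluates the second. For $d=1$
the second is Luo's mean value
$\sum_{t_j\le T}L(1,\Ad\,\psi_j)\sim\zeta(2)^2T^2/12$ \cite{luo}.
\end{proof}

\chapter{Theta Lifting}

\section{Basic Setup}\label{setup}

Let $G=\SL_2\R$, $\e(x)=e^{2\pi ix}$, and
\[
n(x)=\begin{bmatrix}1&x\\&1\end{bmatrix},\quad
a(y)=\begin{bmatrix}y^{\frac12}&\\&y^{-\frac12}\end{bmatrix},\quad
\kappa_\theta=\begin{bmatrix}\cos\theta&\sin\theta\\
-\sin\theta&\cos\theta\end{bmatrix},\quad a_T=a(T^{-2}).
\]
The Weil representations $\omega_1,\omega_2$ of the forms $|X|^2$ and $-|Y|^2$
give a representation $\Omega$ of $G\times G$ on $\mathcal S(B_\infty)$. Its
restriction $\omega$ to the diagonal is the Weil representation of $\nu$. The
theta function
\[
\Theta(g)=\sum_{\gamma\in\ord}\omega(g)\vp(\gamma)
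\]
lives on $\Gamma_0(d)\lmod G$, to which we give the probability measure.

For $\sigma\in\SL_2\Z$, Poisson summation gives
\begin{equation}\label{cusps}
\Theta(\sigma g)=\sum_{\gamma\in\ord^*}c_\sigma(\gamma)\,\omega(g)\vp(\gamma),
\end{equation}
with $c_\sigma$ a bounded function on $\ord^*/\ord$. For $p\mid d$ the order
$\ord_p$ has volume $1/p$. Hence $|c_\sigma(0)|$ is the product of $1/p$ over
those $p\mid d$ which do not divide the lower left entry of $\sigma$. The mean
of $|c_\sigma(0)|^2$ over $\Gamma_0(d)\lmod\SL_2\Z$ is therefore
\begin{equation}\label{czero}
\prod_{p\mid d}\frac{1+p\cdot p^{-2}}{p+1}=\frac1d.
\end{equation}

Given Schwartz functions $\Phi_T$, write $\Theta_T$ for the theta function of
\[
\vp_T(X,Y)=\Omega(a_T,1)\Phi_T(X,Y)=T^{-1}\Phi_T(X/T,Y).
\]
We call the family \emph{admissible} if the $\Phi_T$ are even, converge in
$\mathcal S(B_\infty)$ to some $\Phi$, and satisfy $\omega(g)\vp_T(0)=0$ for
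all $g$. The limit of $\|\Theta_T\|^2$ will involve two Hermitian forms:
\begin{align*}
\mathcal B(\Phi,\Phi')&=\sum_{\varepsilon\in\{\pm1,\pm\iota\}}
\int_{B_\infty}\Phi(\beta)\,\ov{\Phi'(\varepsilon\beta)}\,d\beta,\\
\mathcal C(\Phi,\Phi')&=16\pi\int_0^\infty\!\!\int_\C
\Phi^\circ(r,Y)\,\ov{\Phi'^\circ(r,Y)}\,dY\,r\,dr.
\end{align*}
Here $\Phi^\circ$ is the average of $\Phi$ over rotations of $Y$.

\section{Local Data}

Fix test data and $\xi_1,\dots,\xi_4\in\C$. In the disc centered at $z$ put
$z_a=\xi_a/2T$, so that $T\dist(z_a,z_b)\to|\xi_a-\xi_b|$. Abbreviate
\[
J_{ab}(s)=J_0(s|\xi_a-\xi_b|).
\]
Define a function supported on $\nu>0$ by
\[
\vp_T^{12}(\beta)=\frac T{\nu(\beta)}\,\rho\Big(\frac{\nu(\beta)}{T^2}\Big)\,
k_T(z_1,\beta z_2),
\]
and likewise $\vp_T^{34}$.

\begin{lem}\label{local}
These families are admissible, and their limits satisfy
\begin{align*}
\mathcal B(\Phi^{12},\Phi^{34})
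&=\int_0^\infty h^2\,(J_{13}J_{24}+J_{14}J_{23})\,s\,ds,\\
\mathcal C(\Phi^{12},\Phi^{34})&=\int_0^\infty h^2\,J_{12}J_{34}\,s\,ds.
\end{align*}
The same holds if the $\xi_a$ vary with $T$ and converge.
\end{lem}
\begin{proof}
We have $\vp_T^{12}(0)=0$. Since $k_T$ has integral zero, also
$\int\e(x\nu)\vp_T^{12}\,d\beta=0$ for every $x$. By the Bruhat decomposition
$\omega(g)\vp_T^{12}(0)=0$ for every $g$. The formula
$\beta z_2=(Xz_2+Y)/(\ov Yz_2+\ov X)$ shows that $\Phi_T^{12}$ converges in
$C_c^\infty$ to
\[
\Phi^{12}(re^{i\theta},Y)=r^{-2}\rho(r^2)\,
k\big(2Y/r+e^{i\theta}\xi_2-e^{-i\theta}\xi_1\big).
\]

Now $k*k(\xi)=\frac1{2\pi}\int h^2J_0(s|\xi|)\,s\,ds$, and the mean of
$J_0(s|e^{i\theta}\xi-e^{-i\theta}\xi'|)$ over $\theta$ is
$J_0(s|\xi|)J_0(s|\xi'|)$. Integrating over $Y$, $\theta$ and $r$ in turn, we
get
\[
\int\Phi^{12}\Phi^{34}\,d\beta=\tfrac12\int h^2J_{13}J_{24}\,s\,ds.
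\]
As $\Phi^{34}$ is even and $\Phi^{34}\circ\iota=\Phi^{43}$, this gives
$\mathcal B$. The radial average of $k(\,\cdot+\xi_2-\xi_1)$ has Fourier
transform $hJ_{12}$. Plancherel's formula therefore gives
$\mathcal C=16\pi\cdot\frac18\cdot\frac1{2\pi}\int h^2J_{12}J_{34}\,s\,ds$.
\end{proof}

\section{Shimizu's Lift}

The next lemma is the Parseval form of \cite[Theorem 1]{wat}; compare
\cite{st,kns}. For our local data it has a direct proof.

\begin{lem}\label{parseval}
\[
\langle\Theta_T^{12},\Theta_T^{34}\rangle
=\frac4{\vol(S)^2T^2}\sum_jr_j\,h_T(t_j)^2\prod_{a=1}^4\psi_j(z_a)
+O\Big(\frac{1+\|\Theta_T^{12}\|+\|\Theta_T^{34}\|}{T^{1/9}}\Big).
\]
\end{lem}
\begin{proof}
By (\ref{cusps}) and admissibility, both functions are bounded. Long closed
horocycles equidistribute, so the inner product is the limit as $y\to0$ of the
inner products along $n(x)a(y)$, $0\le x\le1$. By (\ref{pre}),
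\[
\Theta_T^{12}(n(x)a(y))=\frac2{\vol(S)\,T}\sum_{n\ge1}
\frac{\rho(ny/T^2)}{\sqrt n}\,(K_n+K_n^E)\,\e(nx).
\]
Apply Parseval's formula in $x$. The terms $K_n$ give the main term by
(\ref{rs}); the polynomial bound there and the decay of $h_T$ justify taking
the limit termwise. By Lemma \ref{eis}, the terms $K_n^E$ have limiting norm
$O(T^{-1/8+\eps})$.
\end{proof}

\chapter{Theta Integrals}

Throughout this chapter $z$ is Diophantine. We evaluate $\|\Theta_T\|$ without
reference to the spectrum of $S$.

\section{Cusps}

Write $g=n(x)a(y)\kappa_\theta$ and $ga_T=n(x')a(y')\kappa'$. Then
\begin{equation}\label{iwa}
\omega(g)\vp_T(X,Y)=\sqrt{yy'}\;\e(x'|X|^2-x|Y|^2)\,
\Psi(\sqrt{y'}X,\sqrt y\,Y),
\end{equation}
where $\Psi=\Omega(\kappa',\kappa_\theta)\Phi_T$ stays bounded in
$\mathcal S(B_\infty)$. Also
\[
y'=y\big/\big(T^2\cos^2\theta+T^{-2}\sin^2\theta\big).
\]
Hence for fixed $y$ the mean of $y'$ over $\theta$ is $y$. In the same way,
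for fixed $y'$ the mean of $y$ over $\kappa'$ is $y'$.

Put $\hgt(g)=\max_{\sigma\in\SL_2\Z}{\rm Im}(\sigma gi)$. We use the standard
bound for unary theta series,
\begin{equation}\label{unary}
y^{\frac14}\sum_{a\in\Z+a_0}\e(xa^2)\,\phi(a\sqrt y)
\ll\hgt(n(x)a(y))^{\frac14}\qquad(a_0\in\Q\text{ fixed}),
\end{equation}
in which the constant is a Schwartz seminorm of $\phi$.

Integrals over $\Gamma_0(d)\lmod G$ are computed by averaging over $\sigma$ in
(\ref{cusps}), with the measure $\frac3{\pi^2}y^{-2}dx\,dy\,d\theta$,
$|\theta|<\frac\pi2$. Since $n(1)$ permutes the cosets $\sigma$, in a cusp we
may average $x$ over any whole number of periods. Split (\ref{cusps}) as
$\Theta_T^0+\Theta_T^1$, where $\Theta_T^0$ collects the scalars
$\gamma\in\Z$. For $H\ge2$ define
\[
\mathcal U_H=\{\hgt(ga_T)>H\},\qquad\mathcal V_H=\{\hgt(g)>H\}.
\]

\begin{lem}\label{tails}
For an admissible family and $H,H'\ge2$, uniformly in $T$,
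\begin{gather*}
\int_{\mathcal U_H}|\Theta_T|^2\ll H^{-\frac\delta2},\qquad
\int_{\mathcal V_{H'}\setminus\mathcal U_H}|\Theta_T^1|^2
\ll H^{\frac12}H'^{-\frac\delta2},\qquad
\int_{\mathcal V_{H'}\cap\,\mathcal U_H}|\Theta_T^0|^2\ll H^{-\frac12}.
\end{gather*}
Moreover, for arbitrary $\Phi_T$, the $L^2$ norm of $\Theta_T$ on the
complement of $\mathcal U_H\cup\mathcal V_{H'}$ is bounded by a Schwartz
seminorm of $\Phi_T$ which does not depend on $T$.
\end{lem}
\begin{proof}
Write $\gamma=a+v$ with $a\in\frac1{2d}\Z$ and $v\in\frac1{2d}\Lambda$. Left
translation of $g$ by $n(u)$ adds $u$ to $x$ and $x'$, and multiplies the term
$\gamma$ by $\e(u\nu(\gamma))$.

For the first integral take $ga_T$ as the variable, so that $y'>H$. For each
$a$, the mean square over $x'$ of the sum over $v\ne0$ involves only pairs
with $\nu(v)=\nu(v')$. Use (\ref{iwa}) and Lemma \ref{pairs} for the slabs
\[
\eta=Zy'^{-\frac12},\qquad U=Z(y^{-\frac12}+y'^{-\frac12}),
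\qquad Z=1,2,4,\dots
\]
By the rapid decay of $\Psi$, the mean square is
$\ll(1+|a|)^{-4}(y+y')\,y'^{-\delta/2}$. The terms with $v=0$, $a\ne0$ obey
the same bound, and the term $\gamma=0$ vanishes. Sum over $a$ by Minkowski's
inequality and average over $\kappa'$. The result is $O(y'^{1-\delta/2})$,
which we integrate against $y'^{-2}dy'$.

For the second integral take $g$ as the variable. Expand $\Psi$ in Hermite
functions of ${\rm Re}\,X$, say $\Psi=\sum_m\phi_m\otimes f_m$. The seminorms
of $\phi_m$ grow polynomially, and those of $f_m$ decay rapidly. On each coset
of $\Z\oplus\Lambda$, each term now factors. Off $\mathcal U_H$ the unary
factor is $\ll_mH^{1/4}$ by (\ref{unary}). The other factor is
\[
y'^{\frac14}y^{\frac12}\sum_{v\ne0}\e(x'\ell^2-x|Y|^2)\,
f_m(\sqrt{y'}\,\ell,\sqrt y\,Y).
\]
By Lemma \ref{pairs} for the tubes with $\eta=Zy^{-1/2}$ and $U$ as above, its
mean square over $x$ is $\ll y^{1-\delta/2}(1+\sqrt{y'/y})$, with rapid decay
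in $m$. The last bracket has mean at most $2$ over $\theta$. This proves the
second bound, in fact over the whole Siegel set $y>H'$ for any
$H'\ge\frac12$.

Next, (\ref{unary}) gives $|\Theta_T^0|^2\ll y\sqrt{y'}\,\hgt(ga_T)^{1/2}$.
Together with the previous paragraph, this proves the final assertion. For an
admissible family the term $a=0$ is absent, so we gain a further factor
$(1+y')^{-2}$. The set of $x'$ modulo $1$ with $\hgt(ga_T)>H$ has measure
$\ll(1+y')/H$, as one sees by summing over Farey fractions. For fixed $\theta$
we have $dy/y=dy'/y'$, so the third integral is
\[
\ll H^{-\frac12}\int_0^\infty\frac{\sqrt{y'}}{1+y'}\,\frac{dy'}{y'}.\qedhere
\]
\end{proof}

\begin{lem}\label{escape}
For an admissible family and fixed $H'\ge2$,
\[
\int_{\mathcal V_{H'}}|\Theta_T^0|^2\longrightarrow
\tfrac1d\,\mathcal C(\Phi,\Phi).
\]
\end{lem}
\begin{proof}
Since $\Psi$ is even, the mean of $|\Theta_T^0|^2$ over $x$ is
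\[
4|c_\sigma(0)|^2\,yy'\sum_{a\ge1}|\Psi(a\sqrt{y'},0)|^2.
\]
Fix $|\theta|<\frac\pi2$ and note that $yy'\cdot y^{-2}dy=dy'$. As
$T\to\infty$, the lower limit for $y'$ tends to $0$ and $\kappa'\to1$. By
dominated convergence and (\ref{czero}), the limit is
\[
\frac1d\cdot\frac3\pi\cdot8\zeta(2)\int_0^\infty\!\!\int_{-\pi/2}^{\pi/2}
|\omega_2(\kappa_\theta)\Phi(r,0)|^2\,\frac{d\theta}\pi\,r\,dr.
\]
We may replace $\Phi$ here by $\Phi^\circ$. The Laguerre functions
$L_m(4\pi|Y|^2)e^{-2\pi|Y|^2}$ form an orthogonal basis of the radial
functions. They take the value $1$ at $0$, have squared norm $\frac14$ for
$dY$, and have distinct odd weights under $\omega_2(\kappa_\theta)$. So the
inner integral equals $4\int|\Phi^\circ(r,Y)|^2dY$.
\end{proof}

\section{Unipotent Flows}

Let $\tilde G$ and $\mathcal G$ be the metaplectic double covers of $G$ and
${\rm Sp}(V_\infty\otimes\R^2)$. For $f\in\mathcal S(V_\infty)$ and
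$2\alpha\in\Lambda$, the Weil representation of $\mathcal G$ defines
\[
\theta_{\alpha,f}(g)=\sum_{v\in\Lambda+\alpha}\omega(g)f(v)
\qquad(g\in\mathcal G).
\]
Define $\vartheta_{a,\phi}$ on $\tilde G$ in the same way from $\Z+a$. These
functions are invariant under lifts of congruence subgroups, and the products
$\theta\ov\theta$, $\vartheta\ov\vartheta$ descend to the linear groups.

Let $P$ be the orthogonal projection of $V_\infty$ onto the line $Y=0$. The
map $j(g_1,g_2)=P\otimes g_1+(1-P)\otimes g_2$ lifts to
$\tilde G\times G\to\mathcal G$. If $\Phi_T=\phi\otimes f$, then
\begin{equation}\label{split}
\Theta_T(g)=\sum_{(a,\alpha)}\vartheta_{a,\phi}(ga_T)\,
\theta_{\alpha,f}\big(j(ga_T,g)\big).
\end{equation}
The sum is over the two cosets in $\ord$, and either lift of $ga_T$ may be
used. Let $F_z\subset\R$ be the field generated by the entries of $P$ in a
rational basis. For $d=1$ it is $\Q({\rm Re}\,z,|z|^2)$.

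\begin{lem}\label{lie}
Let $\mathfrak l$ be the smallest rational Lie subalgebra whose real points
contain $P\otimes\mathfrak{sl}_2$. Then $\mathfrak l$ is the Lie algebra
either of $\mathbf L={\rm Sp}_6$, or of $\mathbf L={\rm Res}_{F/\Q}\SL_2$
acting on $V\otimes\Q^2\simeq F^2$, where $F$ is a cubic field.
\end{lem}
\begin{proof}
For $U\subset V_\C$ put $\mathfrak s(U)={\rm Sym}^2(U\otimes\C^2)$, a
subalgebra of $\mathfrak{sp}_6=\mathfrak s(V_\C)$. Then $\mathfrak l_\C$ is
generated by the $\mathfrak s(U)$, as $U$ runs over the
${\rm Aut}(\C)$-conjugates of the line $Y=0$. These lines span $V_\C$, since
$\ell$ vanishes on no non-zero rational vector.

The bracket $[\zeta^2,\zeta'^2]$ is a non-zero multiple of $\zeta\zeta'$
whenever $\zeta,\zeta'$ pair non-trivially. So if $U$ and $U'$ are not
orthogonal, then $\mathfrak s(U)$ and $\mathfrak s(U')$ generate
$\mathfrak s(U+U')$.

Join two conjugate lines when they are not orthogonal, and let $U_i$ be the
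spans of the connected components of this graph. Then $V_\C$ is the orthogonal
direct sum of the $U_i$, and $\mathfrak l_\C=\bigoplus\mathfrak s(U_i)$. The
$U_i$ are permuted transitively. So either there is only one of them, or there
are three lines. In the latter case the rational endomorphisms preserving each
line form a cubic field $F$.
\end{proof}

Let $\mu$ be the invariant probability measure on the quotient of
$\mathbf L(\R)$ by a small congruence subgroup, and write
$\check f(v)=f(-v)$.

\begin{lem}\label{mean}
\[
\int\theta_{\alpha,f}\,\ov{\theta_{\alpha',f'}}\,d\mu
=\mathcal M:=\frac{\delta_{\alpha\alpha'}}{{\rm covol}(\Lambda)}\,
\langle f,f'+\check f'\rangle.
\]
The analogous formula holds for the $\vartheta_{a,\phi}$, with $G$ and $\Z$ in
place of $\mathbf L(\R)$ and $\Lambda$.
\end{lem}
\begin{proof}
Put
\[
A(u,w)=\int f(v+\tfrac u2)\,\ov{f'(v-\tfrac u2)}\,\e(\langle v,w\rangle)\,dv.
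\]
Applying $\omega(g)$ to $f$ and $f'$ replaces $A(u,w)$ by $A((u,w)g)$. Poisson
summation then gives
\[
\theta_{\alpha,f}\,\ov{\theta_{\alpha',f'}}(g)=\frac1{{\rm covol}(\Lambda)}
\sum_{u\in\Lambda+\alpha-\alpha'}\ \sum_{w\in\Lambda^*}
\e(-\langle\alpha'+\tfrac u2,w\rangle)\,A((u,w)g).
\]
The term $(0,0)$ of the double sum is
$\delta_{\alpha\alpha'}\langle f,f'\rangle$.

For a symplectic group over a number field, Siegel's mean value theorem
\cite{weil} says that the sum of a Schwartz--Bruhat function over the non-zero
rational vectors has mean equal to its adelic integral. By Lemma \ref{lie} and
strong approximation, the remaining terms therefore contribute $\int A$ times
the average of the exponential factor. These are $2^3\langle f,\check
f'\rangle$ and $2^{-3}\delta_{\alpha\alpha'}$ respectively. The unary case is
identical.
\end{proof}

We use the theorems of Ratner \cite{rat} and Shah \cite{sh1,sh2} in the
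following form. Let $\Gamma$ be an arithmetic lattice in a finite cover of the
real points of a semisimple $\Q$-group, and let $\tau$ be a homomorphism from
$\tilde G$ to this cover. Then the closure of $\Gamma\tau(\tilde G)$ is a
finite-volume orbit of a connected group, whose Lie algebra is that of the
smallest $\Q$-subgroup containing the image of $\tau$. If $g$ has an
absolutely continuous distribution, then $\Gamma\tau(ga_T)$ converges in law
to the invariant probability measure on this orbit. Since the distribution of
$g$ is arbitrary, the limit is moreover independent of $g$.

\begin{lem}\label{equi}
Let $\mathcal K\subset G$ be bounded and measurable. Let $\chi$ be a bounded,
almost everywhere continuous function on a congruence quotient of $G$, with
mean $\chi_0$. Then
\[
\int_{\mathcal K}\chi(ga_T)\,\big(\theta_{\alpha,f}\,
\ov{\theta_{\alpha',f'}}\big)\big(j(ga_T,g)\big)\,dg
\longrightarrow\vol(\mathcal K)\,\chi_0\,\mathcal M.
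\]
If the second theta factor is formed instead at a Diophantine point $z'$ with
$F_{z'}\ne F_z$, the limit is $0$.
\end{lem}
\begin{proof}
Take $\tau(g)=(g,j(g,1))$. The smallest rational Lie algebra containing its
image projects onto $\mathfrak{sl}_2$ and onto $\mathfrak l$. These are simple
over $\Q$ and not isomorphic, so by Goursat's lemma it is
$\mathfrak{sl}_2\oplus\mathfrak l$. Hence $g$, $ga_T$ and $j(ga_T,1)$ become
independent, and the last two equidistribute. Note that $\mathcal M$ is
unchanged when $j(1,g)$ acts on $f$ and $f'$. By Lemma \ref{mean}, the first
assertion follows once we know that
$|\theta_{\alpha,f}(j(ga_T,g))|^2$ is uniformly integrable on bounded sets.

Non-negative variables which converge in law are uniformly integrable if their
means converge to the finite mean of the limit. So we compute the mean over a
box in $(x,y,\theta)$ comprising whole periods in $x$, with $\alpha'=\alpha$
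and $f'=f$. Let $f_1=\omega(j(\kappa',\kappa_\theta))f$. The mean over $x$ is
\[
y\sqrt{y'}\sum_{\nu(v)=\nu(v')}\e\big((x'-x)(\ell^2-\ell'^2)\big)\,
f_1(\sqrt{y'}\,\ell,\sqrt y\,Y)\,\ov{f_1(\sqrt{y'}\,\ell',\sqrt y\,Y')},
\]
where $(\ell,Y)$ and $(\ell',Y')$ are the coordinates of $v$ and $v'$. By
Lemma \ref{pairs} this is $O(1+\sqrt{y'})$, which is bounded in
$L^2(d\theta)$. It therefore suffices to find its limit for fixed $y$ and
$\theta$ with $\cos\theta\ne0$. Then $y'\to0$.

By Lemma \ref{pairs} again, the terms with $\max(|Y|,|Y'|)>Z$ contribute
$O(1/Z)$. Among the others, only finitely many have $v'\ne\pm v$. Indeed,
$|\ell(v-v')\,\ell(v+v')|\le Z^2$, while $|\ell|$ is bounded below on the
non-zero lattice points with $|Y|\le2Z$. So only the terms $v'=\pm v$ survive.
Poisson summation shows that their sum tends to $\mathcal M$, since
$\ell(w)\ne0$ for all $0\neq w\in\Lambda^*$. This proves uniform
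integrability.

For two points take $\tau(g)=(g,j(g,1),j'(g,1))$ in
$G\times\mathcal G\times\mathcal G$. A rational isomorphism
$\mathfrak l\to\mathfrak l'$ carrying $P\otimes Z$ to $P'\otimes Z$ for all
$Z\in\mathfrak{sl}_2$ would force $F_z=F_{z'}$. So Goursat's lemma now gives
$\mathfrak{sl}_2\oplus\mathfrak l\oplus\mathfrak l'$. The limiting measure is
then invariant under $(1,j(c,1),1)$, where $c$ generates the kernel of
$\tilde G\to G$. This element changes the sign of the integrand. Uniform
integrability holds by Cauchy's inequality, so the limit is $0$.
\end{proof}

\section{Norm of the Theta Kernel}

\begin{thm}\label{norm}
For two admissible families at the Diophantine point $z$,
\[
\langle\Theta_T,\Theta_T'\rangle\longrightarrow
\tfrac1d\big(\mathcal B(\Phi,\Phi')+\mathcal C(\Phi,\Phi')\big).
\]
If instead $\Theta_T'$ is formed from the same $\Phi_T$ at a Diophantine point
$z'$ with $F_{z'}\ne F_z$, the limit is $\frac1d\,\mathcal C(\Phi,\Phi)$.
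\end{thm}
\begin{proof}
For the first assertion we may polarize and assume $\Theta_T'=\Theta_T$. Put
$H'=H^{2/\delta}$. By Lemmas \ref{tails} and \ref{escape}, the integral of
$|\Theta_T|^2$ over $\mathcal U_H\cup\mathcal V_{H'}$ tends to
$\frac1d\mathcal C(\Phi,\Phi)$ when $T\to\infty$ and then $H\to\infty$.

On the complement, suppose first that $\Phi_T=\Phi$ is a finite sum of tensors
$\phi\otimes f$, not necessarily admissible. By (\ref{split}) and Lemma
\ref{equi}, the integral has a limit $\mathcal B_H(\Phi)$. By the unary case
of Lemma \ref{mean}, $\mathcal B_H(\Phi)$ increases with $H$ to
\[
\frac2{{\rm covol}(\Z\oplus\Lambda)}\,\mathcal B(\Phi,\Phi)
=\frac1d\,\mathcal B(\Phi,\Phi)\le\frac4d\,\|\Phi\|^2.
\]
Such sums are dense in $\mathcal S(B_\infty)$. By the last assertion of Lemma
\ref{tails}, the limit $\mathcal B_H(\Phi)$ exists whenever $\Phi_T\to\Phi$,
and is continuous in $\Phi$. The bound $\frac4d\|\Phi\|^2$ is uniform in $H$.
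Hence $\mathcal B_H(\Phi)\to\frac1d\mathcal B(\Phi,\Phi)$ for every $\Phi$.

For two points, the scalar parts $\Theta_T^0$ coincide by (\ref{iwa}). So
$\mathcal U_H\cup\mathcal V_{H'}$ contributes as before. The complement
contributes $0$ by the second part of Lemma \ref{equi} and the same density
argument.
\end{proof}

\chapter{Conclusion}

\section{Fourth Moment Identities}

Recall that $z_a=\xi_a/2T$ in the disc centered at $z$, and that
$J_{ab}=J_0(s|\xi_a-\xi_b|)$.

\begin{thm}\label{wick}
Let $z$ be Diophantine. For all $\xi_1,\dots,\xi_4\in\C$,
\[
\E_T\Big(\prod_{a=1}^4\psi_j(z_a)\Big)\longrightarrow
\int_0^1\big(J_{12}J_{34}+J_{13}J_{24}+J_{14}J_{23}\big)\,2s\,ds.
\]
In particular $\E_T\big(\psi_j(z)^4\big)\to3$, while
$\E_T\big(\psi_j(z)^2\big)\to1$. If $z'$ is also Diophantine and
$F_{z'}\ne F_z$, then
\[
\E_T\big(\psi_j(z)^2\psi_j(z')^2\big)\longrightarrow1.
\]
\end{thm}
\begin{proof}
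Let $W$ be the sum of the three pairings. Lemmas \ref{local} and
\ref{parseval} and Theorem \ref{norm} give, for all test data,
\[
T^{-2}\sum_jr_j\,h_T(t_j)^2\prod_a\psi_j(z_a)\longrightarrow
\frac{\vol(S)^2}{4d}\int_0^\infty h^2\,W\,s\,ds.
\]
This holds along any sequence of $T$, with convergent $\xi_a$. Therefore
\[
\sum_{T\le|t_j|\le2T}r_j\,\psi_j(\xi/2T)^4\ll T^2
\]
uniformly for bounded $\xi$. Summing this over smaller dyadic scales verifies
the second hypothesis of Lemma \ref{sharp} for $r_j\psi_j(z_a)^4$. Apply that
lemma to the non-negative sequences
\[
r_j\sum_a\psi_j(z_a)^4\qquad\text{and}\qquad
r_j\Big(\sum_a\psi_j(z_a)^4+\prod_a\psi_j(z_a)\Big),
\]
subtract, and normalize by Lemma \ref{second}. The latter also gives the
second moment.

For two points take all $\xi_a=0$, and form $\Theta_T^{34}$ at $z'$. The proof
of Lemma \ref{parseval} is unchanged, and the second part of Theorem
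\ref{norm} gives the same formula with $W=1$.
\end{proof}

\section{Applications to Quantum Chaos}

Berry \cite{ber} proposed that a chaotic eigenstate of frequency $t$ behaves
locally like the centered Gaussian field with covariance $J_0(t\,\dist)$. The
four-point function of that field is the sum of three pairings. Theorem
\ref{wick} is this prediction, averaged over $s=t/T$ with the Weyl density
$2s\,ds$.

Most earlier work fixes the eigenstate and integrates over $S$. On the modular
surface, Watson \cite{wat} proved that the third moment tends to $0$. The
fourth moment was evaluated by Buttcane--Khan \cite{bk} under the Lindel\"of
Hypothesis, bounded by Ki \cite{ki}, and recently evaluated unconditionally by
Zhu \cite{zhu}. These results say nothing about a prescribed point. There the
Iwaniec--Sarnak conjecture \cite{is} predicts $\psi_j(z)\ll t_j^\eps$, and
Chamizo \cite{cha} conjectured the averaged form
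$\sum_{t_j\le T}\psi_j(z)^4\ll T^{2+\eps}$. Steiner \cite{st} reduced this to
a counting problem, and Assing--Humphries \cite{ah} proved it at Heegner
points.

The two-point formula has a consequence in which the weights no longer appear.
Toth--Zelditch and Dyatlov--Zworski \cite{tz,dz} showed that almost all
eigenstates equidistribute on a curve satisfying an asymmetry condition. On
our surfaces, much thinner sets will do.

\begin{thm}\label{thin}
Let $\mathfrak m$ be a compactly supported probability measure on $\h$.
Suppose that for some $\alpha>0$, the $\eta$-neighborhood of every geodesic
has measure $O(\eta^\alpha)$, uniformly. Then there is a set of indices $j$ of
natural density one along which
\[
\int f\,\psi_j^2\,d\mathfrak m\longrightarrow\int f\,d\mathfrak m
\qquad\text{for all continuous }f.
\]
\end{thm}

For example, $\mathfrak m$ may be any measure on a hyperbolic circle which
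gives arcs of length $\eta$ mass $O(\eta^{2\alpha})$. Its support can then
have arbitrarily small Hausdorff dimension.

Finally, the Diophantine condition in Theorem \ref{wick} cannot be weakened to
the requirement that $z$ avoid all rational geodesics, since their union is
meager.

\begin{thm}\label{fail}
At every CM point, $\E_T(\psi_j(z)^4)\to\infty$. The set of $z$ with
$\limsup_T\E_T(\psi_j(z)^4)=\infty$ is residual.
\end{thm}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{thin}]
If $\nu(v)\ge0$, then $|\ell(v)|\ge\|v\|/\sqrt2$. If $\nu(v)<0$, then by
(\ref{geo}) the set of $z$ with $|\ell(v)|\le\|v\|^{-4/\alpha}$ has measure
$O(\|v\|^{-4})$. By Borel--Cantelli, $\mathfrak m$-almost every point is
Diophantine. Each $z$ shares its field $F_z$ with only countably many points,
and $\mathfrak m$ has no atoms. So $F_z\ne F_{z'}$ for almost every pair.

Let $D$ be the set of $z$ in the support at which $\E_T(\psi_j(z)^4)\le M$ for
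all $T$. By Theorem \ref{wick}, $\mathfrak m(D)\to1$ as $M\to\infty$. Expand
the square below as a double integral. Theorem \ref{wick} and bounded
convergence give
\[
\E_T\Big(\Big|\int_Df\,(\psi_j^2-1)\,d\mathfrak m\Big|^2\Big)\longrightarrow0.
\]
By (\ref{ls}) we have $\sum_{|t_j|\le T}r_j^{-1}\ll T^2$, so Cauchy's
inequality removes the weights:
\[
T^{-2}\sum_{|t_j|\le T}\Big|\int_Df\,(\psi_j^2-1)\,d\mathfrak m\Big|
\longrightarrow0.
\]
By the local Weyl law, the same sum over the complement of $D$ is
$O(1-\mathfrak m(D))$. Let $M\to\infty$, and diagonalize over a countable
dense set of $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fail}]
We resonate with the stabilizer of $z$, as in \cite{is,mil}. Let $b(n)$ count
the $\gamma\in\ord^{(n)}$ fixing $z$. These are the elements of norm $n$ in an
imaginary quadratic order, so $\sum b(n)^2/n$ diverges. For fixed $n$ and
large $T$, only they contribute to (\ref{pre}) with the kernel $k_T^\sharp$
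and $z_1=z_2=z$. Apply Lemmas \ref{eis} and \ref{sharp}, after adding a
constant to $\lambda_j(n)$ to make it non-negative. This gives
\[
\sum_{|t_j|\le T}\lambda_j(n)\,\psi_j(z)^2
=\Big(\frac{\vol(S)}{8\pi}\,\frac{b(n)}{\sqrt n}+o(1)\Big)T^2.
\]
Multiply by $b(n)/\sqrt n$ and sum over $n\le N$. Cauchy's inequality and
(\ref{ls}) yield
\[
\liminf_T\E_T(\psi_j(z)^4)\gg\sum_{n\le N}\frac{b(n)^2}n
\]
for every $N$, which is the first assertion. For each $M$, the set of $z$ such
that $\E_T(\psi_j(z)^4)>M$ for some $T>M$ is open. It contains the CM points,
which are dense. The second assertion follows.
\end{proof}

\end{document}
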